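\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PB}{PB}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sym}{\mathrm{sym}}

\title{Quantum variance on arithmetic hyperbolic three-orbifolds}
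\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula for the quantum variance of microlocal lifts of Hecke--Maass forms on the compact hyperbolic $3$-orbifolds attached to maximal orders in quaternion algebras. The limit is the classical variance of the geodesic flow, multiplied by a central $L$-value.

The theta correspondence leads to shifted sums of Fourier coefficients of a metaplectic form, whose natural upper bound is as large as the main term. We beat that bound by showing that the coefficients concentrate on a sparse set of residue classes and by counting tangencies between conics.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\mu_j$ be the microlocal lifts of the Laplace eigenfunctions on a negatively curved manifold of dimension $n$, and let $\Psi$ be a mean zero observable. The heuristics of Feingold--Peres \cite{FP} and Eckhardt et al.\ \cite{E} predict that the sum of $|\mu_j(\Psi)|^2$ over eigenvalues at most $T^2$ grows linearly in $T$, whatever the dimension, with slope proportional to the variance of $\Psi$ along the geodesic flow. The general upper bound is $O(T^n/\log T)$ \cite{Z}.

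An arithmetic form of the prediction was proved on the modular surface by Luo--Sarnak \cite{LS}, Zhao \cite{Zh} and Sarnak--Zhao \cite{SZ}. Nelson introduced a method based on theta functions and used it to treat $p$-adic quotients \cite{N2} and compact arithmetic surfaces \cite{N3}. In this article we prove such a formula in dimension three. The closest earlier results in that dimension that we know of are upper bounds for moments of symmetric square $L$-functions on Bianchi orbifolds \cite{BF,Qi,LQ}, which correspond to Eisenstein observables.

\subsection{Setting}\label{sec:setting}
Let $F$ be a number field with exactly one complex place $\q$. Let $B$ be a quaternion division algebra over $F$ that ramifies at every real place, and fix a maximal order $\mathcal R$. Let $S$ consist of the infinite places and the set $S_f$ of finite places at which $B$ ramifies. Put $J=\prod_{v\neq\q}J_v$, where $J_v$ is the image of $\mathcal R_v^\times$ for finite $v$ and is $\PB_v^\times$ for real $v$. With $G=\PB^\times_\q=\PGL_2(\C)$ and $K=\mathrm{PU}(2)$, set
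\[
\mathbf X=\PB^\times\backslash \PB^\times_\A/J,\qquad \mathbf Y=\mathbf X/K .
\]
Then $\mathbf Y$ is a compact hyperbolic $3$-orbifold, connected if $F$ has odd narrow class number. Its unit cotangent bundle is $\mathbf X/K_0$, where $K_0$ is the diagonal subgroup of $K$. The geodesic flow is right translation by $g_\rho=\diag(e^{\rho/2},e^{-\rho/2})$. We give $G$ and $\mathbf X$ the measures obtained from hyperbolic volume and the probability measure on $K$.

An \emph{eigenfunction} is a $K$-finite function $\Psi$ on $\mathbf X/K_0$ that belongs to an irreducible automorphic representation $\sigma$ of $\PB^\times_\A$ with $\dim\sigma>1$. It is \emph{even} if it is invariant under $\PB^\times_\p$ for each $\p\in S_f$. It has \emph{type $j$} if it generates the representation of $K$ of dimension $2j+1$. Let $\Psi^\sym$ be the average of $\Psi$ and its time reversal; for $\Psi$ of type $j$, this is $\Psi$ or $0$ according as $j$ is even or odd. The \emph{classical variance} is
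\[
\mathcal V(\Psi_1,\Psi_2)=\int_\R\langle g_\rho\Psi_1^\sym,\Psi_2^\sym\rangle\,d\rho .
\]

Let $\mathcal F$ be the set of automorphic representations $\pi$ with $\dim \pi>1$ that contain a $JK$-invariant unit vector $\varphi_\pi$. These vectors are the Hecke--Maass forms on $\mathbf Y$. Write $1+\nu_\pi^2$ for the Laplace eigenvalue; with finitely many exceptions, we may take $\nu_\pi\geq0$. We then realize $\pi_\q$ on functions on the boundary sphere $S^2$ by
\begin{equation}\label{eq:model}
(gf)(n)=\mathrm{Poisson}(gK,n)^{1+i\nu_\pi}f(g^{-1}n),
\end{equation}
with $\varphi_\pi$ corresponding to $1$ and $g_\rho$ translating towards the pole $n_3=1$. Let $\varphi_{\pi,j}$ correspond to $(2j+1)P_j(n_3)$, where $P_j$ is the Legendre polynomial. Zelditch's \emph{microlocal lift} is
\[
\mu_\pi(\Psi)=\sum_{j\geq0}\int_{\mathbf X}\Psi\,\varphi_{\pi,j}\,\overline{\varphi_\pi}.
\]
For $\Psi$ of type $j$ only the $j$th term survives, so $\mu_\pi(\Psi)=\int\Psi|\varphi_\pi|^2$ when $\Psi$ is a function on $\mathbf Y$. Eigenfunctions that are not even are annihilated by every $\mu_\pi$. As in \cite{N2}, we use the harmonic weights $\iota_\pi=L^{(S)}(\ad\pi,1)$.

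\subsection{Statement of main result}
\begin{theorem}\label{thm:main}
Let $\Psi_1\in\sigma_1$ and $\Psi_2\in\sigma_2$ be even eigenfunctions. Then
\[
\lim_{T\to\infty}\frac1T\sum_{\pi\in\mathcal F:\ 0\leq\nu_\pi\leq T}\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}
\]
exists. It vanishes if $\sigma_1\neq\sigma_2$. If $\sigma_1=\sigma_2=\sigma$, it equals
\[
\frac{c_B}{2\pi}\,L^{(S)}(\sigma,\tfrac12)\,\mathcal V(\Psi_1,\Psi_2),\qquad c_B=\frac{2^{\#S_f}\zeta_F^{(S)}(2)}{\vol(\mathbf Y)} .
\]
\end{theorem}

\begin{remark}
If $\Psi$ is a function on $\mathbf Y$ with eigenvalue $1+\nu^2$, then $\mathcal V(\Psi,\Psi)=\pi\nu^{-1}\tanh(\pi\nu/2)\|\Psi\|^2$.
\end{remark}
\begin{remark}
The sum has $\asymp T^3$ terms, and $\iota_\pi=\nu_\pi^{o(1)}$. Thus the bound $\mu_\pi(\Psi)\ll\nu_\pi^{-1+\eps}$ predicted by the Lindel\"of hypothesis holds in mean square. Its exponent cannot be lowered when the limit is nonzero.
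\end{remark}
\begin{remark}
We do not prove a rate of convergence, and we do not remove the weights $\iota_\pi$.
\end{remark}

\subsection{Comparison with the case of surfaces}
Over any number field, \cite{N2} expresses variance sums through inner products $\langle\theta_1h_1,\theta_2h_2\rangle$, where $\theta_i$ is an elementary theta function and $h_i$ is a theta lift of $\Psi_i$. The task is to replace these by $\langle\theta_1,\theta_2\rangle\langle h_1,h_2\rangle$. In \cite{N2,N3}, the $h_i$ are long translates of essentially fixed forms, and the replacement follows from mixing.

The tempered dual of $\PGL_2(\C)$ has a discrete parameter as well as a continuous one. Laplace eigenfunctions account for only $T^3$ of the $T^4$ representations with parameters up to $T$. Isolating them forces $\theta_i$ and $h_i$ to oscillate together at frequency $T$, and the mixing argument no longer applies.

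\subsection{Discussion of method}
We build $\theta_i$ and $h_i$ from complex Gaussians. This amounts to continuing spherical vectors analytically, as in Sarnak \cite{Sa} and Bernstein--Reznikov \cite{BR}. We then expand in Fourier series. If $b(d)$ denotes the coefficients of $h$, normalized to have mean square $|d|^{-1}$, the diagonal terms have size $T^2$. The other terms are bounded by sums of the shape
\begin{equation}\label{eq:shape}
\sum|b(d_1)b(d_2)|,\qquad d_1+t_1^2=d_2+t_2^2,\quad |d_1|+|t_1|^2=|d_2|+|t_2|^2+O(1),
\end{equation}
with $|d_i|,|t_i|^2\leq T$. There are about $T^3$ terms, so the natural bound for \eqref{eq:shape} is also $T^2$.

Two facts give $o(T^2)$. First, nearly all of the mass $|b(d)|^2$ lies in a set of residue classes of small density. Second, for most $d_1$, its partners $d_2$ do not concentrate in any such set. To give ``most'' the required meaning, we combine a fourth moment bound for $b$ with a power-saving estimate for the variance of the number of partners.

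Bounding a shifted sum by absolute values is Holowinsky's idea \cite{H}. That square roots of central $L$-values are typically small is due to Radziwi\l\l--Soundararajan \cite{RS}; Lester--Radziwi\l\l{} \cite{LR} used this for shifted sums in half-integral weight, assuming GRH. Our use of it is a soft version of the mollification of periods by Blomer--Brumley--Radziwi\l\l{} (see \cite[\S1.4]{AB}). The counting arguments borrow from Jarn\'ik's bound for lattice points on curves and from work on circular maximal functions \cite{Bo,KW}.

\subsection{Organization and notation}
In \S\ref{sec:theta} we state the factorization of inner products (Theorem \ref{thm:factor}). Its arithmetic inputs are in \S\ref{sec:fourier}, its combinatorial inputs in \S\ref{sec:count}, and its proof in \S\ref{sec:proof}. We deduce Theorem \ref{thm:main} in \S\ref{sec:deduce}.

We regard $F$ as a subfield of $\C$ via $\q$, and $|\cdot|$ is the usual modulus. For $z,z'\in\C$, put $[z,z']=\Im(\bar zz')$. For $d\in F$, let $\langle d\rangle$ be the maximum of $1$ and the real absolute values of $d$. We take for $\psi$ the standard character of $\A/F$, and write $\omega^\tau$ for the Weil representation attached to $\psi(\tau\,\cdot)$. The quotient $[\SL_2]=\SL_2(F)\backslash\SL_2(\A)$ has volume one. We write $n(x)$ for upper unipotent matrices, and $\mathbf a(y)=\diag(y^{1/2},y^{-1/2})\in\SL_2(F_\q)$ for $y>0$. The letter $c$ denotes a small positive constant that may change from line to line. We use without comment that the horospheres $\{n(x)\}\diag(z,z^{-1})g$ equidistribute in $[\SL_2]$ as $z\to0$ in $F_\q^\times$.

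\part{Theta functions}

\section{Inner products of Gaussian theta functions}\label{sec:theta}

\subsection{Gaussians}
For $Z\in\SL_2(\C)$ with $Z+Z^*$ positive definite, put
\[
r=1/Z_{22},\qquad z_+=Z_{12}/Z_{22},\qquad z_-=Z_{21}/Z_{22},
\]
and define a Schwartz function on $B_\q=M_2(\C)$ by
\[
\phi_Z(x)=r^2\exp\bigl(-2\pi r\tr(xx^*)+2\pi i(z_+\nr x+z_-\overline{\nr x})\bigr).
\]
For Hermitian $Z$, these are the $\SL_2(\C)$-translates of the standard Gaussian, and $(z_+,r)$ are upper half-space coordinates. By analytic continuation, $\omega^1(g)\phi_Z=\phi_{gZg^*}$ for all $Z$. The hyperbolic Laplacian continues to $\Delta=r^2(4\partial_{z_+}\partial_{z_-}+\partial_r^2)-r\partial_r$.

Let $\varsigma_1,\varsigma_2,\varsigma_3$ be the Pauli matrices. Let $X=\frac12\varsigma_3\otimes1+\frac12\varsigma_1\otimes i$, an element of the complexified real Lie algebra of $G$, acting on functions on $M_2(\C)$ by left translation. Put $\wp(x)=\frac12\tr((\varsigma_3+i\varsigma_1)xx^*)$. Then $X\phi_Z=4\pi r\wp\,\phi_Z$ and $X\wp=0$. We set
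\begin{equation}\label{eq:phij}
\phi_Z^{(j)}=-(2j+1)(\Delta+1)X^j\phi_Z=-(2j+1)(\Delta+1)\bigl((4\pi r\wp)^j\phi_Z\bigr).
\end{equation}
Again $\omega^1(g)\phi^{(j)}_Z=\phi^{(j)}_{gZg^*}$. The operator $\Delta+1$ damps small eigenvalues, which would otherwise cost a logarithm in \eqref{eq:shape}. For large $T$, put
\[
2\alpha=\pi-1/T,\qquad Z_T=\diag(e^{i\alpha},e^{-i\alpha}).
\]

\subsection{Statement of result}
A \emph{datum} consists of a totally positive $\tau\in F^\times$, an even eigenfunction $\Psi$ of some type $j$, and a Schwartz--Bruhat function $\phi_f$ on the finite adeles of $B$ that factors both over the primes and over the decomposition $B=F\oplus B^0$. Given a datum, put
\[
\phi=\phi^{(j)}_{Z_T}(\sqrt\tau\,\cdot)\otimes\bigotimes_{v\text{ real}}e^{-2\pi\tau\nr}\otimes\phi_f,\qquad
\Theta(g)=\int_{[\PB^\times]}\Psi(\gamma)\sum_{x\in B}\omega^\tau(g)\phi(\gamma^{-1}x\gamma)\,d\gamma .
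\]
Since $\phi^{(j)}_{Z_T}$ is a polynomial times a Gaussian, $\Theta$ is a finite sum of products $\theta h$, with $\theta$ an elementary theta function and $h$ a cuspidal theta lift of $\Psi$ \cite[\S3.4]{N2}. For two data, let $\mathcal M(\Theta_1,\Theta_2)$ be the result of expanding $\langle\Theta_1,\Theta_2\rangle$ accordingly and replacing each $\langle\theta_1h_1,\theta_2h_2\rangle$ by $\langle\theta_1,\theta_2\rangle\langle h_1,h_2\rangle$.

\begin{theorem}\label{thm:factor}
Fix two data, with $\tau_1,\tau_2$ either equal or distinct modulo squares. As $T\to\infty$,
\[
\langle\Theta_1,\Theta_2\rangle=\mathcal M(\Theta_1,\Theta_2)+o(T^{6+j_1+j_2}).
\]
\end{theorem}

\section{Fourier coefficients}\label{sec:fourier}
Fix a datum and an element $g^\q$ of the metaplectic group over the places other than $\q$. All upper bounds in this section are uniform for $g^\q$ in a compact set.

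\subsection{Definitions}
The elementary theta functions are sums over $t\in\sqrt\tau F\subseteq\C$, with the term $t$ having frequency $t^2\in F$. Let $a(t)$ be the contribution of the places other than $\q$ to that term at $g^\q$. It is supported on $\sqrt\tau\,\mathfrak a$ for a fixed fractional ideal $\mathfrak a$, and $a(t)\ll e^{-c\langle t^2\rangle}$.

For $d\in F^\times$, choose a square root $w\in\C$. The $x\in B^0$ with $\tau\nr x=d$ form at most one conjugacy class, so the $d$th Fourier coefficient of a theta lift $h$ unfolds to an integral of toric periods of $\Psi$. Let $H\leq G$ be the diagonal torus, and let $\ell$ span the one-dimensional space of $H$-invariant functionals on $\sigma_\q$. If the Schwartz function defining $h$ has $\q$-component $\phi''(\sqrt\tau\,\cdot)$, then the coefficient at $g^\q$ is
\begin{equation}\label{eq:defb}
b(d)f(w),\qquad f(w)=|w|^2\int_{H\backslash G}\phi''(\gamma^{-1}iw\varsigma_3\gamma)\,\ell(\gamma\Psi_\q)\,d\gamma,
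\end{equation}
where $b(d)$ does not depend on $\phi''$. Enlarging $\mathfrak a$, we may assume that $b$ is supported on $\mathfrak a$. Changing the sign of $w$ multiplies $b(d)$ and $f(w)$ by the same fixed sign. Every $f\in C_c^\infty(\C^\times)$ of that parity arises from some $\phi''$. Translating $h$ by $\diag(z,z^{-1})$ replaces $f(w)$ by $|z|f(zw)$.

We may assume that some toric period is nonzero on $\sigma$, since otherwise $\Theta=0$. Then $\gamma\mapsto\ell(\gamma v)$ is bounded for each smooth $v\in\sigma_\q$.

\subsection{The expansion of $\Theta$}
Given $t$ and $d=w^2$, write
\[
N=t^2+d,\qquad m=|t|^2+|d|,\qquad Q=m^2-|N|^2=4[w,t]^2 .
\]

\begin{lemma}\label{lem:expansion}
Let $g_\q\in\SL_2(\C)$, and let $(r,z_\pm)$ be the coordinates of $g_\q Z_Tg_\q^*$. Then
\[
\Theta(n(x)g_\q g^\q)=\sum_{t,d}a(t)b(d)\mathcal W(t,w)\psi(Nx),\qquad
\mathcal W=rA\,e^{-4\pi rm+2\pi i(z_+N+z_-\bar N)},
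\]
where $A=A(t,w,r)$ satisfies $A(t,w,yr)=A(\sqrt y\,t,\sqrt y\,w,r)$ and, for each $n\geq0$,
\begin{equation}\label{eq:Abound}
(r\partial_r)^nA\ll(|r|^2Q+|r|m+1)^{1+j/2}.
\end{equation}
Moreover, $T^{-2-j}A(t,w,Tr)$ converges as $T\to\infty$, uniformly for $t$ bounded, $|w|\asymp|r|\asymp1$ and $\Re r>0$.
\end{lemma}

\begin{proof}
We first apply \eqref{eq:defb} to $\phi''=((r\wp)^j\phi_Z)(t+\cdot)$. Write $\gamma=\gamma_\rho k$ with $\gamma_\rho=\exp(-\rho\varsigma_2/2)$, $\rho\geq0$, $k\in K$. The invariant measure is $d\xi\,dk$, where $\xi=\cosh2\rho$. For $x=t+\gamma_\rho^{-1}iw\varsigma_3\gamma_\rho$, we have
\[
xx^*=|t|^2+|w|^2\xi-2\Re(\bar wt)\sinh\rho\;\varsigma_1+|w|^2\sinh2\rho\;\varsigma_2+2[w,t]\cosh\rho\;\varsigma_3 .
\]
Integrating $\wp(k^{-1}xk)^j\ell(\gamma_\rho k\Psi_\q)$ over $k$ therefore gives
\[
\sum_{e_1+e_2+e_3=j}\Re(\bar wt)^{e_1}|w|^{2e_2}[w,t]^{e_3}p_e(\xi),\qquad
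p_e=(\sinh\rho)^{e_1+e_2}(\cosh\rho)^{e_2+e_3}\ell(\gamma_\rho v_e),
\]
for certain smooth vectors $v_e$. The sum is a smooth $H$-invariant function on $G/K$, and the monomials in $(t,w)$ are linearly independent, so each $p_e$ is smooth on $[1,\infty)$. It vanishes at $1$ to order at least $(e_1+e_2)/2$, and $(\xi\partial_\xi)^np_e\ll\xi^{e_2+(e_1+e_3)/2}$.

Put $\kappa_e(\zeta)=\zeta\int_1^\infty e^{-\zeta(\xi-1)}p_e(\xi)\,d\xi$. Split the integral smoothly at $\xi-1=1/|\zeta|$ and integrate the outer part by parts. Uniformly for $\Re\zeta>0$, this gives $\kappa_e(\zeta)\to p_e(1)$ as $\zeta\to\infty$, and
\[
(\zeta\partial_\zeta)^n\kappa_e(\zeta)\ll
\begin{cases}|\zeta|^{-(e_1+e_2)/2},&|\zeta|\geq1,\\ |\zeta|^{-e_2-(e_1+e_3)/2},&|\zeta|\leq1.\end{cases}
\]
We obtain an expansion of the required form whose amplitude is a constant multiple of
\[
A_0=\sum_e(r\Re\bar wt)^{e_1}(r|w|^2)^{e_2}(r[w,t])^{e_3}\kappa_e(4\pi r|w|^2).
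\]
With $D=r\partial_r$, both ranges of $\zeta$ give $D^nA_0\ll(|r|^2Q+|r|m+1)^{j/2}$. Applying $\Delta+1$ replaces $A_0$ by
\[
(16\pi^2r^2Q-4\pi rm)A_0-8\pi rm\,DA_0+D^2A_0 .
\]
This proves \eqref{eq:Abound}. In the final limit, only a multiple of $r^{2+j}Q[w,t]^j$ survives.
\end{proof}

\subsection{The second moment and the diagonal}
\begin{lemma}\label{lem:second}
For each $n$ and all $M\geq1$, we have $\sum_{|d|\leq M}\langle d\rangle^n|b(d)|^2\ll M$. For two data, there is a constant $C$ such that
\[
\lim_{y\to0}\,y\sum_db_1(d)\overline{b_2(d)}f(\sqrt y\,w)=C\int_\C f
\]
for every bounded, continuous, rapidly decreasing $f$ on $\C^\times$ having the parity of $b_1\overline{b_2}$.
\end{lemma}
\begin{proof}
At a real place $v$, the modulus of $b(d)$ depends on the height $y_v$ of $g_v$ through the factor $y_v^{3/4}e^{-2\pi y_vd_v}$, with $d_v>0$. Choose $h$ so that $|f|\geq1$ on an annulus in \eqref{eq:defb}. Since $h$ is bounded, Parseval's identity at height $1/M$ at $\q$ and height $1/U$ at the real places bounds the sum of $|b(d)|^2$ over $|d|\asymp M$, $\langle d\rangle\asymp U$ by $O(e^{-cU}M)$. The first assertion follows.

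Equidistribution of horospheres gives
\[
|z|^2\sum_d b_1(d)\overline{b_2(d)}\,(f_1\overline{f_2})(zw)\to\langle h_1,h_2\rangle\qquad(z\to0\text{ in }\C^\times).
\]
By the first assertion, the limit is a measure evaluated at $f_1\overline{f_2}$. It transforms under $\C^\times$ like Lebesgue measure, so it is a multiple of Lebesgue measure. The first assertion also controls the regions near $0$ and $\infty$.
\end{proof}

The constant term of $\Theta_1\overline{\Theta_2}$ is a sum over $(t_1,d_1,t_2,d_2)$ with $N_1=N_2$. We call the terms with $t_1^2=t_2^2$ \emph{diagonal}.

Let $g_\q=\mathbf a(y)k$ with $k\in\mathrm{SU}(2)$, and let $(u,\sqrt{1-u^2}\,e^{i\vartheta})$ be the first row of $k\varsigma_3k^*$. Under Haar measure, $u\in[-1,1]$ and $\vartheta$ are independent and uniform. Put
\[
s=\sin\alpha\,\sqrt{1-u^2},\qquad \beta=\sqrt{1-s^2}\asymp|u|+1/T .
\]
Then
\begin{equation}\label{eq:W}
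r=\frac{y(\cos\alpha+iu\sin\alpha)}{\beta^2},\qquad |r|=\frac y\beta,\qquad
\mathcal W=rA\exp\bigl(-4\pi r(m+s\Re(e^{i\vartheta}N))\bigr).
\end{equation}

\begin{lemma}\label{lem:diag}
Fix $g_\q$ with $u\neq0$. The diagonal terms at $g_\q g^\q$ sum to $\mathcal M(\Theta_1,\Theta_2)+o(T^{6+j_1+j_2})$. Their sum is $O(T^{6+j_1+j_2})$ locally uniformly in such $g_\q g^\q$.
\end{lemma}
\begin{proof}
For a function $f(t_1,t_2,w)$, put
\[
\mathcal D_y(f)=y^2\sum_{t_1^2=t_2^2}\sum_da_1(t_1)\overline{a_2(t_2)}\,b_1(d)\overline{b_2(d)}\,f(\sqrt y\,t_1,\sqrt y\,t_2,\sqrt y\,w).
\]
By Poisson summation in $t_1$ and Lemma \ref{lem:second}, $\mathcal D_y(f)\to\mathcal D_0(f)$ as $y\to0$, where $\mathcal D_0$ is a linear combination of Lebesgue measures on the two subspaces $t_2=\pm t_1$.

Take $f=\mathcal W_1(t_1,w)\overline{\mathcal W_2(t_2,w)}$. Then $\mathcal D_y(f)$ is the sum of the diagonal terms at $\mathbf a(y)g_\q g^\q$. For each pair of products $\theta_1h_1,\theta_2h_2$, that sum is the constant term of $\theta_1\overline{\theta_2}$ times the constant term of $h_1\overline{h_2}$. As $y\to0$, the former tends to $\langle\theta_1,\theta_2\rangle$, by Poisson summation and the formula of \cite[\S3.7.1]{N2}. The latter tends to $\langle h_1,h_2\rangle$. Hence $\mathcal M=\mathcal D_0(f)$.

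With $f_T=f(\sqrt T\,\cdot)$, we get $\mathcal D_1(f)-\mathcal M=T^2(\mathcal D_{1/T}(f_T)-\mathcal D_0(f_T))$. The phases in \eqref{eq:W} cancel on the diagonal, and $T\cos\alpha\to1/2$. By Lemma \ref{lem:expansion}, the functions $T^{-4-j_1-j_2}f_T$ on $t_2=\pm t_1$ are therefore bounded and rapidly decreasing uniformly in $T$, and converge locally uniformly on $w\neq0$. Both assertions follow.
\end{proof}

\subsection{The fourth moment}
Let $\p$ be a prime at which $B$ splits, of norm $q$. Let $\lambda(\p)$ be the normalized Hecke eigenvalue of $\sigma$, and let $\omega_\p(n)$ be the value of its spherical function at distance $n$ in the tree. With $\theta_0=7/64$, we have by \cite{BB}
\begin{equation}\label{eq:spherical}
\omega_\p(1)=\frac{\lambda(\p)q^{1/2}}{q+1},\qquad \omega_\p(n)\ll(n+1)q^{-n(1/2-\theta_0)} .
\end{equation}

\begin{lemma}\label{lem:fourth}
For each $n$ and all $M\geq1$, we have $\sum_{|d|\leq M}\langle d\rangle^n|b(d)|^4\ll M^\eps$.
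\end{lemma}
\begin{proof}
Let $\chi_d$ be the character attached to $F(\sqrt{-d/\tau})$. Let $\Sigma$ consist of a fixed large finite set of places and the primes dividing $d$. Apply Waldspurger's formula \cite{W} to the toric period that computes the $d$th coefficient of $h$. Up to a factor $(2+\mathrm Nd)^{o(1)}$, the squared modulus of that coefficient is $|L^{(\Sigma)}(\sigma\otimes\chi_d,\frac12)\prod_{v\in\Sigma}I_v(d)|$, where
\[
I_v(d)=\int_{\PB_v^\times}\langle g\Psi_v,\Psi_v\rangle\int_{\tau\nr x=d}\phi''_v(g^{-1}xg)\overline{\phi''_v(x)}\,dx\,dg .
\]
Here the inner integral uses the fibre measure, and $\vol(J_v)=1$ for $v\neq\q$.

At $\q$, translate a fixed $\phi''$ with $f(1)=1$ by $\diag(w^{-1},w)$. The coefficient is then $b(d)/|w|$, and $I_\q(d)\ll|d|^{-2}$ by homogeneity. At a real place, $I_v(d)\ll e^{-cd_v}$. At a ramified finite place, $I_v(d)\ll1$.

At a split prime, let $o$ be the valuation of $d$, and let $\varpi$ be a uniformizer. After a fixed dilation, we may suppose that $o\geq0$ and $\phi''_v\ll1_{\mathcal R_v^0}$. For $g$ at distance $n$, the inner integral is bounded by $q^{-n}$ times the density of the form $x_1^2+\varpi^nx_2x_3$ at $-d/\tau$. That density is
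\[
\ll\sum_{l\geq n}q^{n-l}\,\#\{x_1\bmod\varpi^l:\ x_1^2\equiv-d/\tau\}\ll q^{\lfloor\min(n,o)/2\rfloor}.
\]
Such $g$ have volume $\asymp q^n$, so \eqref{eq:spherical} gives $I_v(d)\ll(o+1)^2q^{2\theta_0\lfloor o/2\rfloor}$. If $\mathfrak f^2$ is the largest square dividing the numerator of $(d)$, we conclude that
\[
|b(d)|^2\ll e^{-c\langle d\rangle}|d|^{-1+\eps}\,\mathrm N\mathfrak f^{2\theta_0}\,|L(\sigma\otimes\chi_d,\tfrac12)| .
\]
The quadratic large sieve over $F$ \cite[Thm 1.1]{GL} has constant $(M_1M_2)^\eps(M_1+M_2)$ for squarefree ideals of norms at most $M_1$ and $M_2$. With the approximate functional equation, it gives in the usual way $\sum|L(\sigma\otimes\chi,\frac12)|^2\ll M_1^{1+\eps}$, summed over quadratic $\chi$ whose conductor has norm at most $M_1$. In the range $|d|\asymp M$, $\langle d\rangle\asymp U$, the conductor of $\chi_d$ has norm $\ll U^{O(1)}M^2/\mathrm N\mathfrak f^2$, and each pair $(\mathfrak f,\chi_d)$ occurs $O((UM)^\eps)$ times. Since $\sum\mathrm N\mathfrak f^{4\theta_0-2}$ converges, the lemma follows.
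\end{proof}

\subsection{Concentration on a sparse set}
\begin{proposition}\label{prop:sparse}
Fix $\tau_1,\tau_2\in F^\times$ and $\varrho>0$. There are an ideal $\m$, prime to $\mathfrak a\tau_1\tau_2$, and a set $\mathcal A$ of residue classes modulo $\m$ with the following properties.
\begin{enumerate}
\item For each $d$, at most a proportion $\varrho$ of the pairs $(x_1,x_2)$ modulo $\m$ satisfy $d+\tau_1x_1^2-\tau_2x_2^2\in\mathcal A$.
\item $\limsup_{M\to\infty}M^{-1}\sum_{|d|\leq M,\ d\notin\mathcal A}|b(d)|^2\leq\varrho$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $h$ with $|f|\geq1$ on an annulus; we may assume that $h\neq0$. Let $\m$ be a product of distinct odd primes at which all of our data are unramified. For a function $\eta$ modulo $\m$, let $h_\eta$ be the theta lift obtained by multiplying the Schwartz function by $\eta(\tau\nr x)$. This multiplies $b(d)$ by $\eta(d)$, so
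\[
\lim_{y\to0}y\sum_d\eta(d)|b(d)f(\sqrt y\,w)|^2=\langle h_\eta,h\rangle=:\|h\|^2\,\mathbb E(\eta).
\]
Thus $\mathbb E$ is a probability measure on the classes modulo $\m$. By the Rallis inner product formula \cite[\S3.7.2]{N2}, it is the product over $\p\mid\m$ of the measures $\eta\mapsto I(\eta)/I(1)$, where
\[
I(\eta)=\int_{x\in\mathcal R_\p^0}\eta(\tau\nr x)\sum_{\mathcal R'\ni x}\omega_\p(\operatorname{dist}(\mathcal R_\p,\mathcal R'))\,dx
\]
and $\mathcal R'$ runs over maximal orders in $B_\p$. By \cite[\S2.4.4]{N2}, $I(1)=L(\sigma_\p,\frac12)/\zeta_\p(2)$.

Let $\eta_\p(d)$ be the Legendre symbol of $-d/\tau$ modulo $\p$. The maximal orders containing $x$ form an apartment if $-\nr x$ is a square unit, and a single vertex if it is a nonsquare unit. Therefore
\[
I(\eta_\p)=\tfrac12(1-q^{-2})\Bigl(1+2\sum_{n\geq1}\omega_\p(n)\Bigr)-\tfrac12(1-q^{-1})^2,
\]
and \eqref{eq:spherical} gives $\mathbb E(\eta_\p)=\lambda(\p)q^{-1/2}+O(q^{2\theta_0-1})$. Put
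\[
\mathcal X=\sum_{\p\mid\m}\frac{\lambda(\p)}{q^{1/2}}\,\eta_\p,\qquad V=\sum_{\p\mid\m}\frac{\lambda(\p)^2}{q},\qquad\mathcal A=\{\mathcal X\geq V/2\}.
\]
Under $\mathbb E$, the variable $\mathcal X$ has mean $V+O(1)$ and variance at most $V$. On the other hand, for fixed $d$ and uniformly random $(x_1,x_2)$, the variables $\eta_\p(d+\tau_1x_1^2-\tau_2x_2^2)$ are independent with means $O(1/q)$. Hence $\mathcal X(d+\tau_1x_1^2-\tau_2x_2^2)$ has mean $O(1)$ and variance at most $V$.

Chebyshev's inequality, followed in the case of (2) by a dyadic summation, gives both assertions with $O(1/V)$ in place of $\varrho$. By Rankin--Selberg theory, $V$ may be taken arbitrarily large.
\end{proof}

\part{Shifted sums and the variance}

\section{Estimates for shifted sums}\label{sec:count}

\subsection{Statement of results}
Fix $\mathfrak a,\tau_1,\tau_2$, and let $U\geq1$. \emph{In this section, implied constants may depend polynomially on $U$.} Let $\mathcal D$ be the set of nonzero $d\in\mathfrak a$ with $\langle d\rangle\leq U$. Let $\mathcal T_i$ be the set of $\sqrt{\tau_i}\,x$ with $x\in\mathfrak a$ and $\langle x\rangle\leq U$; congruences on $\mathcal T_i$ refer to $x$. Let $b:\mathcal D\to[0,\infty)$ be any function satisfying
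\[
\sum_{|d|\leq M}b(d)^2\ll M,\qquad\sum_{|d|\leq M}b(d)^4\ll M^\eps\qquad(M\geq1).
\]
For $M\geq1$ and $0<P\leq1$, let $\mathcal E(M,P)$ be the set of $(d_1,t_1,t_2)\in\mathcal D\times\mathcal T_1\times\mathcal T_2$ such that
\[
t_1^2\neq t_2^2,\quad d_2:=d_1+t_1^2-t_2^2\in\mathcal D,\quad m_1,m_2\leq M,\quad|m_1-m_2|\leq UP,\quad\gamma_1\leq P .
\]
Here $m_i=|d_i|+|t_i|^2$ and $\gamma_i=|[\sqrt{d_i},t_i]|/M$.

\begin{proposition}\label{prop:crude}
For $0<\eta\leq2$, the sum of $b(d_1)^2$ over the elements of $\mathcal E(M,P)$ with $|t_1^2-t_2^2|\leq\eta M$ is
\[
\ll M^{2+\eps}\bigl((P\eta)^{1/8}+M^{-1/16}\bigr).
\]
\end{proposition}

\begin{proposition}\label{prop:sharp}
Let $\mathcal E'\subseteq\mathcal E(M,P)$ be defined by congruence conditions modulo an ideal $\m$ prime to $\mathfrak a$. Suppose that for each $d_1$, these conditions allow at most a proportion $\varrho$ of the classes of $(t_1,t_2)$. Then
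\[
\sum_{\mathcal E'}\Bigl(\frac{\gamma_1}P\Bigr)^2b(d_1)^2\ll\varrho PM^{3/2}\sum_{|d|\leq M}\frac{b(d)^2}{|d|^{1/2}}+O_\m(M^{2-c}),
\]
where the first implied constant does not depend on $\m$. In particular, the sum over all of $\mathcal E(M,P)$ is $\ll M^2(P+M^{-c})$.
\end{proposition}

\subsection{Geometric preliminaries}
By the product formula, the sets $\mathcal D\cup\{0\}$, $\mathcal T_i$ and $\mathcal T_i-\mathcal T_i$ are $\gg1$-separated in $\C$, and each class modulo $\m$ in $\mathcal T_i$ is $\gg(\mathrm N\m)^{1/2}$-separated. By the divisor bound, a nonzero element of $F$ has $O(M^\eps)$ representations as $t_1^2-t_2^2$ with $|t_i|^2\leq M$.

For the rest of \S\ref{sec:count} we rescale. We divide each $t_i$ by $\sqrt M$, keep only the points in the unit disc, and put $w=\sqrt{d_1/M}$. A convex set then contains
\[
\ll1+\sqrt M\cdot\text{diameter}+M\cdot\text{area}
\]
points of $\mathcal T_i$. Put $\gamma=|[w,t_1]|$ and $\gamma^*=\max(\gamma,M^{-1/2})$. Since $\sum_{d_1} b(d_1)^2/|w|\ll M$, we have
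\begin{equation}\label{eq:diagcount}
\sum_{|d_1|\leq M}b(d_1)^2\,\#\{t_1:\gamma\leq P\}\ll M^2(P+M^{-1/2}).
\end{equation}

Give $\C\times\R$ the quadratic form $\mathbf Q(N,m)=m^2-|N|^2$, with bilinear form $(\cdot,\cdot)$. The vectors $\mathbf c(t)=(t^2,|t|^2)$ are null, and $(\mathbf c(t),\mathbf c(t'))=2[t,t']^2$. Put
\[
\Phi(w,t_1,t_2)=\tfrac14\mathbf Q(\mathbf c(w)+\mathbf c(t_1)-\mathbf c(t_2))=[w,t_1]^2-[w,t_2]^2-[t_1,t_2]^2 .
\]
On $\mathcal E(M,P)$, the argument of $\mathbf Q$ is $(d_2,|d_2|+m_1-m_2)/M$. Hence
\begin{equation}\label{eq:conditions}
\Phi\ll P/M,\qquad\gamma\ll P,\qquad M^{-1/2}\ll|w|\ll1,\qquad|t_2|\ll|w|+|t_1| .
\end{equation}
For given $(w,t_1)$, the solutions $t_2$ lie near an ellipse through $t_1$.

\begin{lemma}\label{lem:ellipse}
Fix $(w,t_1)$, and let $t,t'$ both satisfy \eqref{eq:conditions} in place of $t_2$. Then
\[
\min_\pm|t\pm t'|\ll(|[t,t']|+M^{-1/2})/\gamma^* .
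\]
For given $t$, there are $O(1/\gamma^*)$ such $t'\in\mathcal T_2$ with $|[t,t']|\leq M^{-1/2}$.
\end{lemma}
\begin{proof}
If $\gamma\ll M^{-1/2}$, the first assertion is trivial. In that case $t'$ lies in a rectangle with sides $O(\mu)$ and $O(M^{-1/2}/\mu)$, where $\mu=|w|+|t_1|$, and this contains $O(\sqrt M)$ points.

Otherwise, the linear map $t\mapsto\gamma^{-1}([w,t],[t_1,t])$ sends $t$ and $t'$ to within $O(1/(M\gamma^2))$ of the unit circle. Its inverse has norm $O(1)$ and determinant $\pm\gamma$. The sine of the angle between the two images is thus $\asymp|[t,t']|/\gamma$, which gives the first assertion. In the second, $t'$ lies in two convex sets of diameter $O(M^{-1/2}/\gamma)$ and area $O(1/(M\gamma))$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:crude}}
We may assume that $P,\eta\geq M^{-1/2}$. Let $n(w,t_1)$ count the $t_2$ that satisfy \eqref{eq:conditions} and $0<|t_1^2-t_2^2|\leq\eta$. We claim that
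\begin{equation}\label{eq:claim}
\sum_{t_1}\int\gamma^*\,n(w,t_1)^2\,dw\ll M^{1+\eps}E,\qquad E=(P\eta)^{1/2}+M^{-1/4}.
\end{equation}

Granting this, consider the $d_1$ with $|w|\asymp\omega$. For each of them, $\sum_{t_1}1/\gamma^*\ll M^{1+\eps}/\omega$. By Cauchy--Schwarz, their contribution is
\[
\ll\bigl(M^{1+\eps}/\omega\bigr)^{1/2}\Bigl(\sum_{d_1,t_1}\gamma^*n(w,t_1)^2\Bigr)^{1/2}.
\]
Under \eqref{eq:conditions}, we have $\nabla_w\Phi\ll|[w,t_1]|+|[w,t_2]|\ll\min(P,\omega)$. So, after enlarging the constants, \eqref{eq:conditions} persists on a disc of radius $\asymp1/M$ about $w$. If we first replace $P$ by $1$, it persists on a disc of radius $\asymp1/(M\omega)$. In either case $\gamma^*$ changes by a bounded factor, and the discs attached to distinct $d_1$ may be taken disjoint. Thus \eqref{eq:claim} bounds the contribution by
\[
M^{2+\eps}\min(E^{1/2}\omega^{-1/2},\omega^{1/2})\leq M^{2+\eps}E^{1/4},
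\]
as required. It remains to prove \eqref{eq:claim}.

\subsubsection*{The first moment}
Fix $(t_1,t_2)$, and put $\sigma=|t_1^2-t_2^2|$. As a function of $w$, $\Phi$ is $[w,t_1-t_2][w,t_1+t_2]$ plus a constant. The set where $\Phi\ll P/M$ therefore has area
\[
\ll M^\eps\min\Bigl(\frac P{M|[t_1,t_2]|},\Bigl(\frac P{M\sigma}\Bigr)^{1/2}\Bigr).
\]
For $a,\sigma_0\geq M^{-1/2}$, there are $\ll M^{2+\eps}a\sigma_0$ pairs with $|[t_1,t_2]|\leq a$ and $\sigma\leq\sigma_0$. Indeed, $t_2$ lies in two rectangles with sides $O(a/|t_1|)$ and $O(\sigma_0/|t_1|)$, we have $\sum_{t_1\neq0}|t_1|^{-2}\ll M^{1+\eps}$, and $t_1=0$ gives $O(M)$ pairs. By the divisor bound, there are also $\ll M^\eps(M\sigma_0)^2$ pairs with $0<\sigma\leq\sigma_0$, for any $\sigma_0$.

Now sum dyadically. The pairs with $|[t_1,t_2]|>M^{-1/2}$ contribute $O(M^{1+\eps}P\eta)$. The remaining pairs with $\sigma>M^{-1/2}$ contribute $O(M^{1+\eps}(P\eta)^{1/2})$. The rest contribute $O(M^{3/4+\eps})$. Hence
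\begin{equation}\label{eq:firstmoment}
\sum_{t_1}\int n(w,t_1)\,dw\ll M^{1+\eps}E .
\end{equation}

\subsubsection*{The second moment}
The square $n^2$ counts pairs $(t_2,t_3)$. By Lemma \ref{lem:ellipse}, there are $O(n/\gamma^*)$ pairs for which one of $[t_1,t_2]$, $[t_1,t_3]$, $[t_2,t_3]$ has modulus at most $M^{-1/2}$. These are covered by \eqref{eq:firstmoment}.

For the other pairs, restrict $\gamma$ to a dyadic range, and let the three brackets have dyadic sizes $M^{-1/2}\leq a_1\leq a_2\leq a_3$. For fixed $(t_1,t_2,t_3)$, we claim that the admissible $w$ have area
\begin{equation}\label{eq:three}
\ll(P/M)^2/(a_1a_2a_3).
\end{equation}
To see this, use $\SL_2(\R)$ to move $t_1$ to $(1,0)$, and write $w=(\xi,\gamma)$, up to sign. For $t=(t',t'')$,
\[
1-\gamma^{-2}\Phi(w,t_1,t)=t'^2+C_1t't''+C_2t''^2,\qquad C_1=-2\xi/\gamma,\quad C_2=(1+\xi^2)/\gamma^2 .
\]
The map $(\xi,\gamma)\mapsto(C_1,C_2)$ has Jacobian $4/\gamma^4$. The conditions at $t_2$ and $t_3$ confine two linear forms in $(C_1,C_2)$ to intervals of length $O(P/(M\gamma^2))$, and the determinant of those forms is $\pm[t_1,t_2][t_1,t_3][t_2,t_3]$. This proves \eqref{eq:three}.

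To count triples, let $t$ be the point common to the two smallest brackets. One other point is within $O(\sqrt\eta)$ of $\pm t$ and has bracket $O(a_1)$ with $t$. The third has bracket $O(a_2)$ with $t$, and is within $O(a_2/\gamma)$ of $\pm t$ by Lemma \ref{lem:ellipse}. The number of triples is thus
\[
\ll\sum_{t\neq0}\frac{Ma_1\sqrt\eta}{|t|}\cdot\frac{Ma_2^2}{|t|\gamma}\ll\frac{M^{3+\eps}a_1a_2^2\sqrt\eta}\gamma .
\]
Multiplying by $\gamma^*\asymp\gamma$ and by \eqref{eq:three} gives $O(M^{1+\eps}P^2\sqrt\eta)$. This proves \eqref{eq:claim}. \qed

\subsection{Tangencies}
\begin{lemma}\label{lem:tangent}
There are absolute constants $\delta,c>0$ with the following property. Let $\mathcal P$ be any set of pairs $(t_1,t_2)$ with $|[t_1,t_2]|\geq M^{-\delta}$. Let $W_{t_1}$ be smooth functions supported on $|w|\leq2$, with $n$th derivatives $O_n(M^{n\delta})$. Let $k$ be a Schwartz function on $\R$ whose Fourier transform vanishes near $0$. Then for $M^{1/4}\leq R\ll M^{1+\delta}$,
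\[
\int\Bigl|\sum_{\mathcal P}W_{t_1}(w)\,R\,k(R\Phi(w,t_1,t_2))\Bigr|^2dw\ll M^{4-c},
\]
uniformly for $k$ in bounded subsets of the Schwartz space.
\end{lemma}
\begin{proof}
Choose constants $0<\delta<\delta_1<\delta_2$, with $\delta_2$ small and each of the others sufficiently small relative to the next. Write $\lesssim$ for $\ll M^{O(\delta_1)}$. Expand the square as a sum of integrals $I$ indexed by $(t_1,t_2),(t_3,t_4)\in\mathcal P$. Put
\[
\mathbf s=\mathbf c(t_1)-\mathbf c(t_2),\qquad\mathbf s'=\mathbf c(t_3)-\mathbf c(t_4).
\]
Then $|\mathbf Q(\mathbf s)|,|\mathbf Q(\mathbf s')|\geq M^{-2\delta}$, and the two phases are
\[
4\Phi=2(\mathbf c(w),\mathbf s)+\mathbf Q(\mathbf s),\qquad4\Phi'=2(\mathbf c(w),\mathbf s')+\mathbf Q(\mathbf s').
\]
With negligible error, we restrict to $|\Phi|,|\Phi'|\leq M^{\delta_1/4}/R$.

\subsubsection*{Transverse conics}
By direct calculation, the Jacobian $\mathcal J$ of $w\mapsto(\Phi,\Phi')$ satisfies
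\[
\mathcal J^2=-\mathbf Q\bigl((\mathbf c(w),\mathbf s')\mathbf s-(\mathbf c(w),\mathbf s)\mathbf s'\bigr)
=-\tfrac14\mathbf Q(\mathbf s)\mathbf Q(\mathbf s')\mathbf Q(\mathbf s-\mathbf s')+O(M^{\delta_1/4}/R).
\]
Suppose that $|\mathbf Q(\mathbf s-\mathbf s')|>M^{\delta_1}/R$. Then $\mathcal J^2\gg M^{\delta_1-4\delta}/R$ on the region of integration, and the map is a local diffeomorphism there with at most four points in each fibre. Take $(\Phi,\Phi')$ as variables. The resulting density is smooth, and each derivative costs $O(M^\delta/\mathcal J^2)=O(RM^{-\delta_1/2})$. All moments of $k$ vanish, so $I$ is negligible.

\subsubsection*{Tangent conics}
We may now assume that
\begin{equation}\label{eq:tangent}
\mathbf Q(\mathbf s-\mathbf s')=\mathbf Q(\mathbf v)+2(\mathbf v,\mathbf c(t_4))\lesssim1/R,\qquad\mathbf v:=\mathbf s-\mathbf c(t_3).
\end{equation}
Put $\sigma=|\mathbf s-\mathbf s'|$ and $\mathbf u=\mathbf Q(\mathbf s')\mathbf s-\mathbf Q(\mathbf s)\mathbf s'$. The map $\mathbf s\mapsto\mathbf s/\mathbf Q(\mathbf s)$ is an involution, so $\sigma\lesssim|\mathbf u|$. On the region of integration, $1\lesssim|w|$ and $(\mathbf c(w),\mathbf u)\lesssim1/R$. This confines $\arg w$ to a set of measure $\lesssim(R\sigma)^{-1/2}$. For each argument, the condition on $\Phi$ confines $|w|^2$ to an interval of length $\lesssim1/R$. Therefore
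\begin{equation}\label{eq:Ibound}
I\lesssim\min\bigl(R,(R/\sigma)^{1/2}\bigr).
\end{equation}

Fix $(t_1,t_2,t_3)$. Since $\mathbf c(t_3)$ is null, $|\mathbf v|\gg|\mathbf Q(\mathbf s)|$. So the quadratic polynomial in $t_4$ in \eqref{eq:tangent} has a second directional derivative $\gg M^{-2\delta}$. It follows that $t_4$ lies within $\lesssim R^{-1/2}$ of the union of a conic and a line. If $\sigma\leq\sigma_0$, then $t_4$ also lies in two discs of radius $\lesssim\sigma_0$. For $\sigma_0\geq M^{-1/2}$, this leaves $\lesssim M\sigma_0R^{-1/2}$ values of $t_4$; there are $\lesssim1$ values with $\sigma\leq M^{-1/2}$. By \eqref{eq:Ibound}, $\sum_{t_4}|I|\lesssim M$.

Now $\mathbf Q(\mathbf v)=\mathbf Q(\mathbf s)-2(\mathbf s,\mathbf c(t_3))$ is a quadratic polynomial in $t_3$ of the same kind. Hence $\lesssim M^{3-\delta_2/2}$ triples have $|\mathbf Q(\mathbf v)|\leq M^{-\delta_2}$. Their total contribution is $\lesssim M^{4-\delta_2/2}$, which is acceptable.

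\subsubsection*{The remaining triples}
Suppose that $|\mathbf Q(\mathbf v)|>M^{-\delta_2}$, and let $\lesssim$ now allow factors $M^{O(\delta_2)}$. Then $1\lesssim\sigma$, and \eqref{eq:tangent} places $t_4$ within $\lesssim1/R$ of a nondegenerate conic centred at $0$. We show that there are $\lesssim MR^{-5/9}$ such $t_4$. Together with \eqref{eq:Ibound}, this bounds the remaining contribution by $M^{4+O(\delta_2)}R^{-1/18}$, and completes the proof.

If $R\leq M^{9/10}$, the trivial count $\lesssim M/R+\sqrt M$ suffices. Let $R>M^{9/10}$. There are $\lesssim M^{2/5}$ solutions $t_4$ that have no other solution within distance $M^{-2/5}$. For each of the others, $t_4+z$ is also a solution, for one of $O(M^{1/5})$ differences $z$ with $M^{-1/2}\ll|z|\leq M^{-2/5}$. Subtracting the two instances of \eqref{eq:tangent} places $t_4+z/2$ within $\lesssim M^{-2/5}$ of a line through $0$ determined by $z$. Along a line through $0$, the polynomial \eqref{eq:tangent} has derivative $\gg M^{-\delta_2}$ near its zeros. So $t_4$ lies in two discs of radius $\lesssim M^{-2/5}$, which contain $\lesssim M^{1/5}$ points. The total is $\lesssim M^{2/5}\ll MR^{-5/9}$.
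\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}
Take $\delta$ from Lemma \ref{lem:tangent}. By Proposition \ref{prop:crude}, we may assume that $P\geq M^{-\delta/4}$, and then discard the terms with $\gamma\leq M^{-\delta/2}$. If $\gamma>M^{-\delta/2}$ and $|[t_1,t_2]|<M^{-\delta}$, then $t_1^2-t_2^2\ll M^{-\delta/2}$ by Lemma \ref{lem:ellipse}. Proposition \ref{prop:crude} disposes of these terms too.

Fix the class of $d_1$ modulo $\m$, and let $\mathcal P$ be the set of allowed pairs with $|[t_1,t_2]|\geq M^{-\delta}$. Choose a Schwartz function $\chi\geq1_{[-1,1]}$ with compactly supported Fourier transform. Let $W_{t_1}(w)$ be $(\gamma/P)^2$, smoothly truncated to $\gamma\ll P$ and $|w|\leq2$. For a suitable $R\asymp M/P$, the sum of $(\gamma/P)^2$ over the remaining pairs attached to $d_1$ is
\[
\ll\frac PM\,\mathcal N(w'),\qquad\mathcal N(w')=\sum_{\mathcal P}W_{t_1}(w')\,R\,\chi(R\Phi(w',t_1,t_2)),
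\]
for every $w'$ in a disc of radius $\asymp P/M$ about $w$.

Let $R_0=M^{1/4}$. Decompose $R\chi(Rx)$ dyadically in frequency. The frequencies above $R_0$ give $O(\log M)$ functions to which Lemma \ref{lem:tangent} applies. The remainder is $O(R_0(1+R_0|x|)^{-2})$. Accordingly $\mathcal N=\mathcal N_1+\mathcal N_0$, with $\|\mathcal N_1\|_2\ll M^{2-c}$. Average over the discs, which we may take disjoint, and apply Cauchy--Schwarz. The contribution of $\mathcal N_1$ is
\[
\ll\frac PM\Bigl(\sum b(d)^4\Bigr)^{1/2}\frac MP\,\|\mathcal N_1\|_2\ll M^{2-c}.
\]

For $M$ large in terms of $\m$, a product of two discs of radius $1/R_0$ contains $\ll\varrho(M/R_0^2)^2$ allowed pairs. The majorant $R_0(1+R_0|\Phi|)^{-2}$ is essentially constant on such a product. Its integral over $t_2$ is $O(\min(1/\gamma,R_0))$, because $t_2\mapsto([w,t_2],[t_1,t_2])$ has determinant $\pm\gamma$. Hence
\[
\mathcal N_0(w)\ll\varrho M^2\int_{|t_1|\ll1,\ \gamma\ll P}\frac{\gamma+1/R_0}{P^2}\,dt_1\ll\frac{\varrho M^2}{|w|}.
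\]
Multiplying by $b(d_1)^2P/M$ and summing over $d_1$ gives the first term in the proposition. \qed

\section{Proof of Theorem \ref{thm:factor}}\label{sec:proof}
By Lemmas \ref{lem:second} and \ref{lem:fourth}, the results of \S\ref{sec:count} apply to $\langle d\rangle^n|b(d)|$ for any fixed $n$. We write $\tilde b$ for this function, with $n$ large.

\subsection{The cusp}
\begin{lemma}\label{lem:cusp}
The measures $T^{-6-2j}|\Theta(g)|^2\,dg$ on $[\SL_2]$ have bounded mass and are tight as $T\to\infty$.
\end{lemma}
\begin{proof}
By reduction theory, $[\SL_2]$ is covered by the elements $n(x)\mathbf a(y)kg^\q$ with $y\gg1$ and $g^\q$ in a compact set. The measure in $y$ is $y^{-3}dy$. Let $I(y_0)$ be the average of $T^{-6-2j}|\Theta|^2$ over $x$, over $k$, and smoothly over $y\asymp y_0$. Put $M=T/y_0\ll T$. It suffices to show that
\begin{equation}\label{eq:cusp}
I(y_0)\ll1+M^{-c}\log T .
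\end{equation}

Use \eqref{eq:W}, and put $\Lambda=(m+s\Re(e^{i\vartheta}N))/(\beta^2M)$. The exponential in $\mathcal W$ has modulus at most $e^{-c\Lambda}$. We have
\[
\Lambda\geq\frac m{2M},\qquad\Lambda\geq\frac{\sqrt Q}{\beta M},\qquad\int e^{-c\Lambda}\,d\vartheta\ll\beta\Bigl(\frac Mm\Bigr)^{1/2}.
\]
Here the second bound follows from $(m-s|N|)^2-\beta^2Q=(|N|-sm)^2$, and the third from $m+s|N|\cos\vartheta\geq m(1+\cos\vartheta)/2$. By \eqref{eq:Abound},
\begin{equation}\label{eq:Acusp}
T^{-2-j}(r\partial_r)^nA\ll\Bigl(\frac Q{(\beta M)^2}+\frac1{\beta T}\Bigr)(1+\Lambda)^{O(1)} .
\end{equation}

Expand $|\Theta|^2$. The $x$-integral forces $N_1=N_2$, and leaves the phase $-4\pi(m_1-m_2)\Im r$, which is linear in $y$. Suppose first that $|u|\geq T^{-7/4}$. Then $|\Im r|\gg1/P_0$, where $P_0=\max(\beta,T^{-1/4})$. Integrate by parts in $y$, bound each product by the sum of the squares of its two factors, and integrate over $\vartheta$. The contribution to $I(y_0)$ is
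\[
\ll\int\frac{\mathcal S(u)}{\beta M^2}\,du,\qquad
\mathcal S(u)=\sum_{N_1=N_2}U^{-n}\Bigl(\frac M{m_1}\Bigr)^{1/2}\Bigl(\frac{Q_1}{(\beta M)^2}+\frac1{\beta T}\Bigr)\tilde b(d_1)^2 .
\]
Here $n$ is as large as we wish, and $U$ is the least power of $2$ that exceeds all of $\langle t_i^2\rangle$, $\langle d_i\rangle$, $m_i/M$, $\sqrt{Q_1}/(\beta M)$ and $|m_1-m_2|/P_0$.

We may therefore fix $U$ and allow constants to depend polynomially on it. Since then $1\ll m_1\ll M$, we may assume that $M\gg1$. The off-diagonal terms with $m_1$ in a dyadic range lie in $\mathcal E(M',P)$, where $M'\asymp m_1$ and $P\asymp\min(1,P_0M/M')$. The diagonal terms are bounded by \eqref{eq:diagcount}.

If $\beta\geq T^{-1/4}$, then $Q_1/(\beta M)^2\ll(\gamma_1/P)^2$ and $1/(\beta T)\leq T^{-3/4}$. We apply Proposition \ref{prop:sharp} to the first weight and Proposition \ref{prop:crude} to the second. If $\beta<T^{-1/4}$, both weights are $O(1)$, and we apply Proposition \ref{prop:crude} with $P\ll T^{-1/4}M/M'$. In both cases, summing over $M'$ gives $\mathcal S(u)\ll M^2(\beta+M^{-c})$. Since $\int du/\beta\ll\log T$, this agrees with \eqref{eq:cusp}.

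If $|u|<T^{-7/4}$, then $\beta\asymp1/T$. We drop the condition on $m_1-m_2$, allow $O(M)$ values of $t_2$, and use \eqref{eq:diagcount}. This gives $\mathcal S(u)\ll M^{5/2}$, which contributes $O(T^{-3/4}M^{1/2})=O(T^{-1/4})$.
\end{proof}

\subsection{Unfolding}
Let $\mathbf N$ be the upper unipotent subgroup. Fix a nonnegative $\Upsilon\in C_c^\infty(\mathbf N(\A)\backslash\SL_2(\A))$ of integral one, supported where $|u|\geq1/2$. For $Y\geq1$, put
\[
E_Y(g)=Y^{-2}\sum_{\gamma\in\mathbf N(F)\backslash\SL_2(F)}\Upsilon(\mathbf a(Y)\gamma g).
\]

We claim that $E_Y(g)\ll1$, uniformly in $Y$ and $g$. The nonzero terms correspond to vectors of the lattice $F^2g$ that have length $\asymp\sqrt Y$ at $\q$, have length $\asymp1$ at the other places, and are primitive outside a fixed finite set of places. If these vectors lie on a single $F$-line, there are $O(1)$ of them. Otherwise, two of them span a fundamental domain for $F^2g$, of volume one. Its translates by all of the vectors are disjoint and lie in a box of volume $O(Y^2)$. This proves the claim.

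The same bound holds for the derivatives of $E_Y$. By equidistribution of horospheres, $E_Y\to1$ weakly as $Y\to\infty$, and hence locally uniformly. Lemma \ref{lem:cusp} now shows that
\[
\lim_{Y\to\infty}\limsup_{T\to\infty}\,T^{-6-j_1-j_2}\Bigl|\int(1-E_Y)\Theta_1\overline{\Theta_2}\Bigr|=0 .
\]
It thus suffices to prove Theorem \ref{thm:factor} with $\int E_Y\Theta_1\overline{\Theta_2}$ in place of $\langle\Theta_1,\Theta_2\rangle$, for fixed $Y$. This integral unfolds to an average of the constant term of $\Theta_1\overline{\Theta_2}$ over a compact set on which $|u|\geq1/2$. By Lemma \ref{lem:diag} and dominated convergence, the diagonal terms give $\mathcal M(\Theta_1,\Theta_2)+o(T^{6+j_1+j_2})$.

\subsection{The off-diagonal terms}
Fix $k$ and $g^\q$, and integrate by parts in $y$ as before. By \eqref{eq:Acusp}, the off-diagonal terms contribute
\begin{equation}\label{eq:off}
\ll T^{4+j_1+j_2}\sum_UU^{-n}\sum_{\mathcal E(UT,1)}(\gamma_1+T^{-1})(\gamma_2+T^{-1})\,\tilde b_1(d_1)\tilde b_2(d_2),
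\end{equation}
where $U$ runs over powers of $2$. The set $\mathcal E=\mathcal E(UT,1)$ is symmetric in the two indices, because the condition $\gamma_1\leq1$ is automatic. By Cauchy--Schwarz and Proposition \ref{prop:crude}, the terms involving $T^{-1}$ contribute $O(U^{O(1)}T^{1+\eps})$ to the inner sum. By Cauchy--Schwarz and Proposition \ref{prop:sharp}, the whole inner sum is $O(U^{O(1)}T^2)$, uniformly in $k$ and $g^\q$. By dominated convergence, it remains to show for fixed $U$ and $g^\q$ that
\[
\mathcal S:=\sum_{\mathcal E}\gamma_1\gamma_2\,|b_1(d_1)b_2(d_2)|=o(T^2).
\]

Let $\varrho>0$, and take $\m$ and $\mathcal A$ from Proposition \ref{prop:sparse}, applied to $b_2$. Split $\mathcal S$ according to whether $d_2\in\mathcal A$. By Cauchy--Schwarz and the last assertion of Proposition \ref{prop:sharp},
\[
\mathcal S\ll T\Bigl(\sum_{\mathcal E,\ d_2\in\mathcal A}\gamma_1^2|b_1(d_1)|^2\Bigr)^{1/2}+T\Bigl(\sum_{\mathcal E,\ d_2\notin\mathcal A}\gamma_2^2|b_2(d_2)|^2\Bigr)^{1/2}.
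\]
The first sum is $\ll\varrho T^2+o(T^2)$, by Proposition \ref{prop:sharp} and Proposition \ref{prop:sparse}(1). For the second, apply Proposition \ref{prop:sharp} with the indices exchanged, with no congruence conditions, and with $b=|b_2|1_{d\notin\mathcal A}$. By Proposition \ref{prop:sparse}(2) and partial summation, this sum is also $\ll\varrho T^2+o(T^2)$. Hence $\limsup\mathcal S/T^2\ll\varrho^{1/2}$, with a constant independent of $\varrho$. Letting $\varrho\to0$ completes the proof. \qed

\section{Deduction of the main theorem}\label{sec:deduce}
By linearity, we may assume that $\Psi_i$ has type $j_i$.

\subsection{Microlocal lifts}
In the model \eqref{eq:model}, induction gives $X^j1=(1+i\nu)_j(n_3+in_1)^j$, where $(\cdot)_j$ is the rising factorial. The $K_0$-average of $(n_3+in_1)^j$ is $P_j(n_3)$. So for $\Psi$ of type $j$ and $\nu_\pi$ real,
\begin{equation}\label{eq:mutilde}
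\tilde\mu_\pi(\Psi):=(2j+1)\int_{\mathbf X}\Psi\cdot X^j\varphi_\pi\cdot\overline{\varphi_\pi}=(1+i\nu_\pi)_j\,\mu_\pi(\Psi).
\end{equation}
Write $v\otimes\bar v'$ for the operator $\langle\cdot,v'\rangle v$. On the representation $\pi_\nu$ given by \eqref{eq:model}, consider the operators
\[
O_j=\tfrac12(2j+1)\bigl(X^j1\otimes\bar1+1\otimes\overline{\bar X^j1}\bigr).
\]
Using the Hilbert--Schmidt inner product, put
\[
\mathcal I(\nu)=\frac{\nu^2}{2\pi^2}\int_G\langle\pi_\nu(g)O_{j_1}\pi_\nu(g)^{-1},O_{j_2}\rangle\,\langle g\Psi_1,\Psi_2\rangle\,dg .
\]
This vanishes when $\sigma_1\neq\sigma_2$, as does $\mathcal V(\Psi_1,\Psi_2)$.

\subsection{The variance identity}
Put $k_T(\nu)=\nu^4\sinh(2\alpha\nu)/\sinh(\pi\nu)$.

\begin{lemma}\label{lem:identity}
We have
\[
\sum_{\pi\in\mathcal F}\iota_\pi k_T(\nu_\pi)\tilde\mu_\pi(\Psi_1)\overline{\tilde\mu_\pi(\Psi_2)}
=c_BL^{(S)}(\sigma_1,\tfrac12)\int_0^\infty k_T(\nu)\mathcal I(\nu)\,d\nu+o(T^{5+j_1+j_2}).
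\]
\end{lemma}
\begin{proof}
We run the argument of \cite[\S4.4, \S4.5.1]{N2} with different archimedean vectors in the similitude Weil representation $\Omega$. At $\q$ we take $(y,x)\mapsto\phi^{(j_i)}_{Z_T}(\sqrt y\,x)$. At a real place we take $(y,x)\mapsto1_{y>0}e^{-2\pi y\nr x}$. At the finite places we keep the choices made there. Call the result $\phi_i\in\Omega$, and let $\boldsymbol\Theta_i$ be the cusp form on $[\PGL_2]$ attached to $(\phi_i,\Psi_i)$ in \cite[\S3.6]{N2}.

For $y\in\C^\times$, define $f_{i,y}(g)=|y|^2\phi^{(j_i)}_{Z_T}(\sqrt{y/\nr g}\,g)$ on $G$. Before the operators in \eqref{eq:phij} are applied, this function is bi-$K$-invariant. Since $\int_0^\infty e^{-\zeta\cosh\rho}\sin(\nu\rho)\sinh\rho\,d\rho=\nu K_{i\nu}(\zeta)/\zeta$, its spherical transform is then
\[
|y|\,r\,K_{i\nu}(4\pi r|y|)\,e^{2\pi i(z_+y+z_-\bar y)} .
\]
On this, $-(\Delta+1)$ acts by $\nu^2$. Thus $f_{i,y}$ annihilates the non-spherical representations, and
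\[
\pi_\nu(f_{i,y})=W_\nu(y)\,(2j_i+1)\,X^{j_i}1\otimes\bar1,\qquad W_\nu(y)=\nu^2e^{i\alpha}|y|K_{i\nu}(4\pi e^{i\alpha}|y|).
\]
The symmetrization $\mathfrak Sf(g)=(f(g)+f(g^{-1}))/2$ satisfies $\pi_\nu(\mathfrak Sf_{i,y})=W_\nu(y)O_{j_i}$ for real $\nu$.

The functions $f_{i,y}$ decay faster than exponentially, so the pretrace formula applies to them. Comparing Whittaker functions as in \cite[\S4.4.6]{N2} gives
\[
\boldsymbol\Theta_i=\sum_{\pi\in\mathcal F}\tilde\mu_\pi(\Psi_i)\,\Phi_\pi ,
\]
where $\Phi_\pi$ lies in the Jacquet--Langlands lift of $\pi$. Up to a constant, its Kirillov vector is $W_{\nu_\pi}$ at $\q$, is $1_{y>0}ye^{-2\pi y}$ at the real places, and is as in \cite{N2} elsewhere. The $\Phi_\pi$ are orthogonal, and $\|\Phi_\pi\|^2$ is a fixed multiple of $\iota_\pi\|W_{\nu_\pi}\|^2$ \cite[\S4.4.4]{N2}. By \cite[6.521.3]{GR},
\[
\int_0^\infty|K_{i\nu}(e^{i\alpha}x)|^2x\,dx=\frac{\pi\sinh2\alpha\nu}{2\sinh\pi\nu\,\sin2\alpha},
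\]
so $\|W_\nu\|^2$ is a fixed multiple of $k_T(\nu)/\sin2\alpha$.

By \cite[\S3.6.5, \S4.4.9]{N2}, $\langle\boldsymbol\Theta_1,\boldsymbol\Theta_2\rangle$ is a finite linear combination, independent of $T$, of inner products $\langle\Theta_1,\Theta_2\rangle$ of the kind considered in Theorem \ref{thm:factor}. The same combination of the $\mathcal M(\Theta_1,\Theta_2)$ is evaluated in \cite[\S3.7.3]{N2} for arbitrary $\phi_i\in\Omega$. Normalize $\langle\boldsymbol\Theta_1,\boldsymbol\Theta_2\rangle$ to be $\sum\iota_\pi\|W_{\nu_\pi}\|^2\tilde\mu_\pi(\Psi_1)\overline{\tilde\mu_\pi(\Psi_2)}$. The local computations away from $\q$ in \cite[\S4.4.5, \S4.5.1]{N2} then show that this combination equals
\[
c_BL^{(S)}(\sigma_1,\tfrac12)\int_G\int_{\C^\times}\langle\Ad(g)\mathfrak Sf_{1,y},\mathfrak Sf_{2,y}\rangle_{L^2(G)}\,\langle g\Psi_1,\Psi_2\rangle\,d^\times y\,dg .
\]
The spherical Plancherel measure is $\nu^2d\nu/2\pi^2$ on $\nu>0$, so the double integral is $\int_0^\infty\|W_\nu\|^2\mathcal I(\nu)\,d\nu$. We conclude by applying Theorem \ref{thm:factor} and multiplying through by $\sin2\alpha\asymp1/T$.
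\end{proof}

\subsection{The main term}
\begin{lemma}\label{lem:mainterm}
As $\nu\to\infty$, $\ \mathcal I(\nu)=(i\nu)^{j_1}(-i\nu)^{j_2}\bigl(\mathcal V(\Psi_1,\Psi_2)/2\pi+o(1)\bigr)$.
\end{lemma}
\begin{proof}
Let $v,v'$ be fixed smooth functions on $S^2$, and let $n_\pm$ be the poles. Substituting $e^{-x}=\cosh\rho-n_3\sinh\rho$ in \eqref{eq:model} gives
\[
\langle g_\rho v,v'\rangle=\frac1{2\sinh\rho}\int_{-\rho}^\rho e^{i\nu x}\mathcal H(x)\,dx,
\]
where $\mathcal H(x)$ is the average of $v(g_\rho^{-1}n)\overline{v'(n)}$ over a circle of latitude. The latitudes of $n$ and $g_\rho^{-1}n$ are monotone in $x$, so the variation of $\mathcal H$ is bounded uniformly in $\rho$. Integration by parts shows that $2i\nu\sinh\rho\,\langle g_\rho v,v'\rangle$ is bounded, and that for fixed $\rho$ it equals
\[
e^{i\nu\rho}(v\bar v')(n_+)-e^{-i\nu\rho}(v\bar v')(n_-)+o(1).
\]

Call the function $v\bar v'$ the symbol of the operator $v\otimes\bar v'$. Up to $O(1/\nu)$, the operator $(i\nu)^{-j}O_j$ is a sum of two fixed operators of rank one. Its limiting symbol $s_j$ is $(2j+1)(n_3+in_1)^j$ for even $j$, and $0$ for odd $j$.

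Write $g=k_2^{-1}g_\rho k_1$, so that $dg=4\pi\sinh^2\rho\,d\rho\,dk_1\,dk_2$. The Hilbert--Schmidt pairing of two rank one operators is one matrix coefficient times the conjugate of another. The factor $\langle g\Psi_1,\Psi_2\rangle$ decays exponentially, so dominated convergence applies, and the terms involving $e^{\pm2i\nu\rho}$ disappear by the Riemann--Lebesgue lemma. Thus $(i\nu)^{-j_1}(-i\nu)^{-j_2}\mathcal I(\nu)$ tends to
\[
\frac1{2\pi}\sum_\pm\int_0^\infty\iint(k_1s_{j_1})(n_\pm)\,\overline{(k_2s_{j_2})(n_\pm)}\,\langle g_\rho k_1\Psi_1,k_2\Psi_2\rangle\,dk_1\,dk_2\,d\rho .
\]
By Schur orthogonality, $\int_K(ks_{j_i})(n_\pm)\,k\Psi_i\,dk=\Psi_i^\sym$. Finally, $\langle g_\rho\Psi_1^\sym,\Psi_2^\sym\rangle$ is even in $\rho$.
\end{proof}

\subsection{Completion of the proof}
Let $C$ be the limit asserted in Theorem \ref{thm:main}, and put $n=4+j_1+j_2$. For $\nu\geq1$, we have $k_T(\nu)=\nu^4(e^{-\nu/T}+O(e^{-\nu}))$. The finitely many $\pi$ with $\nu_\pi\notin[1,\infty)$ contribute $O(1)$.

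Taking $\Psi_1=\Psi_2$ in Lemmas \ref{lem:identity} and \ref{lem:mainterm}, and using \eqref{eq:mutilde} and positivity, we first obtain
\begin{equation}\label{eq:upper}
\sum_{0\leq\nu_\pi\leq T}\iota_\pi|\mu_\pi(\Psi_i)|^2\ll T .
\end{equation}
Now consider the complex measures
\[
\mathfrak v_T=\frac1T\sum_{\nu_\pi\geq0}\iota_\pi\,\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}\,\delta_{\nu_\pi/T}.
\]
By \eqref{eq:upper}, $|\mathfrak v_T|([0,x])\ll x+1/T$. Applying the two lemmas with $T/z$ in place of $T$ gives
\[
\int x^ne^{-zx}\,d\mathfrak v_T(x)\to C\int_0^\infty x^ne^{-zx}\,dx\qquad\text{for each }z>0 .
\]
By uniqueness of Laplace transforms, every vague limit point of $\mathfrak v_T$ on $(0,\infty)$ is $C\,dx$. When $\Psi_1=\Psi_2$ the measures are positive, so they put asymptotically small mass on small neighbourhoods of $0$ and $1$. By Cauchy--Schwarz, the same holds for $|\mathfrak v_T|$ in general. Hence $\mathfrak v_T([0,1])\to C$, which is Theorem \ref{thm:main}. \qed

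\end{document}
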